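\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{fact}[proposition]{Fact}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aff}{Aff}
\newcommand{\kk}{\mathrm{k}^{\mathrm M}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Oc}{\mathcal O}
\newcommand{\eps}{\epsilon}
\newcommand{\sm}{\smallsetminus}

\title{Homomorphisms of mod-$\ell$ Milnor K-rings and the Hom-form of Bogomolov's program}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
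We show that the Hom-form of the mod-$\ell$ Bogomolov--Pop conjecture holds over an algebraically closed field if and only if that field is uncountable. The positive half extends to arbitrary uncountable base fields. It implies Hom-forms for pro-$\ell$ abelian-by-central and absolute Galois groups, and it shows that real and $p$-adic function fields of dimension at least two are determined by their Witt rings.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Around 1990, {\sc Bogomolov} \cite{Bo} proposed that a function field of dimension $\geq2$ over an algebraically closed field is encoded in a two-step nilpotent quotient of its Galois group. The sharpest version of this proposal uses coefficients in $\Z/\ell$, and is then a statement about the mod-$\ell$ Milnor K-ring. {\sc Topaz} \cite{To18} proved enough of it to deduce the mod-$\ell$ form of the {\sc Ihara/Oda-Matsumoto} conjecture. For \emph{isomorphisms}, the full statement was recently obtained by {\sc OpenAI} \cite{OA1}.

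An anabelian theorem should recover the maps between objects as well as the objects. One therefore asks for the \emph{Hom-form}: does every non-degenerate \emph{homomorphism} come from a rational map? This question of functoriality is raised, for instance, by {\sc Bogomolov-Rovinsky-Tschinkel} \cite{BRT}. In this paper we answer it in the mod-$\ell$ context. The answer depends on the cardinality of the base field.

Fix a prime $\ell$. All fields have characteristic $\neq\ell$. A {\bf function field} $K|k$ is a finitely generated extension in which $k$ is algebraically closed. We write $\kk_*(F)$ for the mod-$\ell$ Milnor K-ring of a field $F$, and $[f]\in\kk_1(F)=F^\times/\ell$ for the class of $f$. The perfect closure $F^i$ has the same ring \cite[\S3.1]{To18}, so an embedding $\iota:K\to L^i$ induces a map $\iota_*:\kk_1(K)\to\kk_1(L)$.

\medskip\noindent{\bf Main Theorem:} {\em For an algebraically closed field $k$, the following are equivalent.
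\begin{enumerate}
\item The field $k$ is uncountable.
\item Let $K|k$ be any function field of dimension $\geq2$, and $L$ any function field over an algebraically closed field. Then every injective homomorphism of graded rings $\kk_*(K)\to\kk_*(L)$ is given in degree one by $\eps\cdot\iota_*$, for a field embedding $\iota:K\to L^i$ and some $\eps\in(\Z/\ell)^\times$.
\end{enumerate}}
\medskip

The two implications are special cases of Theorems \ref{A} and \ref{B} below.

\subsection{The Main Result -- Uncountable Base Fields}

A {\bf Milnor morphism} is a linear map $\phi:\kk_1(F)\to\kk_1(L)$ such that $\{\phi[f],\phi[1-f]\}=0$ for all $f\neq0,1$. Equivalently, $\phi$ extends to a homomorphism of graded rings.

Let $K|k$ and $L|\kappa$ be function fields, and let $F$ be any field containing $K$. Write $\bar\phi$ for the composition of $\phi$ with $\kk_1(L)\to\kk_1(L\bar\kappa)$. We say that $\phi$ is {\bf non-degenerate on $K|k$} if:
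\begin{enumerate}
\item[(N1)] the image of $\kk_1(k)$ under $\bar\phi$ is countable;
\item[(N2)] the kernel of $\bar\phi$ on $\kk_1(K)$ has countable image in $\kk_1(K)/\kk_1(k)$;
\item[(N3)] the induced map $\kk_2(K)\to\kk_2(L\bar\kappa)$ is non-zero.
\end{enumerate}
Here ``countable'' includes ``finite.'' Condition (N1) holds if $k$ is algebraically closed or a local field. It also holds whenever $\phi$ sends constants to constants.

\begin{maintheorem}\label{A}
Let $k$ be an uncountable field, $K|k$ a function field of dimension $\geq2$, and $F$ any extension of $K$. Let $L|\kappa$ be any function field, and let $\phi:\kk_1(F)\to\kk_1(L)$ be a Milnor morphism which is non-degenerate on $K|k$. Then there exist a valuation $v$ of $F$ which is trivial on $K$, an embedding $\iota:Fv\to L^i$ of its residue field with $\iota(k)\subset\kappa^i$, and $\eps\in(\Z/\ell)^\times$, such that
\[ \phi[u]=\eps\cdot[\iota(\bar u)]\quad\text{for every $v$-unit $u$.} \]
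The triple $(v,\iota,\eps)$ is unique, except that in characteristic $p$ one may replace $(\iota,\eps)$ by $(\Frob^n\circ\iota,\,p^{-n}\eps)$ with $n\in\Z$.
\end{maintheorem}

For $F=K$ this says that $\phi=\eps\cdot\iota_*$. For $L=K$ it says that every Milnor retraction $\kk_1(F)\to\kk_1(K)$ is given on units by a $K^i$-valued place.

\subsection{The Main Result -- Countable Base Fields}

\begin{maintheorem}\label{B}
Let $k$ be a countable algebraically closed field and put $K=k(x,y)$. Let $L$ be any function field of dimension $\geq2$ over any algebraically closed field. Then there is an injective homomorphism of graded rings $\kk_*(K)\to\kk_*(L)$ which is not of the form $\eps\cdot\iota_*$ in degree one.
\end{maintheorem}

For example, each of the rings $\kk_*(\bar{\mathbb Q}(x,y))$ and $\kk_*(\bar{\mathbb F}_p(x,y))$ embeds in the other. So the theorem of \cite{OA1}, which is valid over these fields, cannot be extended there from isomorphisms to embeddings.

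\subsection{Galois Variants}

Let $k$ and $\kappa$ be algebraically closed, and trivialize $\Z_\ell(1)$ over both. Write $\Pi^c_K$ for the maximal pro-$\ell$ abelian-by-central quotient of $\Gal_K$, and $\mathcal G^c_K$ for the mod-$\ell$ abelian-by-central quotient of \cite[\S1.4]{To18}. By Kummer theory and the Merkurjev-Suslin theorem \cite{MS}, a continuous homomorphism
\[ \mathcal G^c_L\to\mathcal G^c_K,\qquad \Pi^c_L\to\Pi^c_K\qquad\text{or}\qquad\Gal_L\to\Gal_K \]
induces a Milnor morphism $\kk_1(K)\to\kk_1(L)$; see \cite[\S4]{To18}. We call the homomorphism {\bf essential} if the resulting map on $\kk_2$ is non-zero.

\begin{maintheorem}\label{C}
Let $K|k$ and $L|\kappa$ be function fields over algebraically closed fields, with $k$ uncountable and $K|k$ of dimension $\geq2$.
\begin{enumerate}
\item An essential open homomorphism $\mathcal G^c_L\to\mathcal G^c_K$ is induced, on mod-$\ell$ abelianizations, by an embedding $K\to L^i$, up to a scalar in $(\Z/\ell)^\times$.
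\item An essential open homomorphism $\Pi^c_L\to\Pi^c_K$ is induced, on abelianizations, by an embedding $K\to L^i$, up to a scalar in $\Z_\ell^\times$.
\item An essential open homomorphism $\Gal_L\to\Gal_K$ is induced by an embedding $K^{\rm sep}\to\bar L$ which maps $K$ into $L^i$.
\end{enumerate}
\end{maintheorem}

Openness alone is not enough. For $k=\kappa$ and $t\in L$ general, $\Gal_L$ maps onto the free profinite group $\Gal_{k(t)}$, which maps onto $\Gal_K$. We do not know whether (2) and (3) hold for countable $k$.

\subsection{Real and $p$-adic Variants}

\begin{maintheorem}\label{D}
Let $K|k$ and $L|\kappa$ be function fields of dimension $\geq2$ over uncountable fields, with $k^\times/\ell$ and $\kappa^\times/\ell$ countable. Then every isomorphism of graded rings $\kk_*(K)\cong\kk_*(L)$ is given in degree one by $\eps\cdot\iota_*$, for an isomorphism $\iota:K^i\cong L^i$.

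In particular, two function fields of dimension $\geq2$ over local fields of characteristic zero are isomorphic if and only if their Witt rings are isomorphic.
\end{maintheorem}

For Witt rings of \emph{curves} over local fields, see {\sc G{\l}adki-Marshall} \cite{GM}.

\subsection{Earlier Work}

The pro-$\ell$ program was carried out over $\bar{\mathbb F}_p$ by {\sc Bogomolov-Tschinkel} and {\sc Pop} (see \cite{BT08}, \cite{Po1}), and over all algebraically closed fields in \cite{OA2}. Mod-$\ell$ reconstruction with additional data, in dimension $\geq5$, is due to {\sc Topaz} \cite{To16}, \cite{To18}. These results and \cite{OA1} concern isomorphisms. We use none of these reconstruction theorems, and we do not recover \cite{OA1} or \cite{OA2} for countable fields.

The known results on homomorphisms start from more information. {\sc Mochizuki} \cite{Mo} uses the Galois action of a sub-$p$-adic base field. {\sc Pop} \cite{Po2} assumes compatibility with decomposition groups and rational quotients. The papers \cite{BT09} and \cite{BRT} work with $K^\times/k^\times$ rather than its reduction modulo $\ell$, as do the reconstruction theorems of {\sc Cadoret-Pirutka} \cite{CP}.

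Three of our ingredients have clear precedents. Lemma \ref{rule} is the tame symbol computation which underlies the theory of commuting pairs \cite{Bo}. The use of uncountability to produce a pencil is modeled on {\sc Bogomolov-Pirutka-Silberstein} \cite{BPS}, who found a similar countable/uncountable dichotomy for disjoint divisors on affine varieties. Recovering a field from an affine group acting on a curve is an idea familiar from {\sc Evans-Hrushovski} \cite{EH}.

\subsection{A Guide Through the Paper}

Section \ref{s:summary} fixes notation and outlines the argument, and \S\ref{s:pencils} collects geometric generalities. Theorem \ref{A} is proved in \S\S\ref{s:families}--\ref{s:main}. Section \ref{s:countable} proves Theorem \ref{B}, and depends only on \S\ref{s:pencils}. Theorems \ref{C} and \ref{D} are deduced in \S\ref{s:final}.

\section{Notation and a Summary}\label{s:summary}

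Except in \S\ref{s:descent} and \S\ref{s:proofD}, the field $\kappa$ is algebraically closed. We write $p$ for its characteristic exponent, and fix a normal projective model $Y$ of $L|\kappa$. A {\bf divisor} always means a prime divisor on $Y$.

A class $g\in\kk_1(L)$ has an order $\ord_Dg\in\Z/\ell$ along each divisor $D$, and $\supp g$ is the finite set of $D$ with $\ord_Dg\neq0$. For $D\notin\supp g$, the restriction $g|_D\in\kk_1(\kappa(D))$ is defined by choosing a representative which is a unit along $D$. We say that $g$ is {\bf trivial on $D$} if $D\notin\supp g$ and $g|_D=0$. We use the same notation at the points of a curve.

The phrase {\bf almost all $a\in k$} means all but \emph{countably} many. The word {\bf general} refers to a non-empty Zariski open condition.

An isomorphism matches the valuations of two fields, but a homomorphism need not. We therefore work only with divisors on the target. The proof of Theorem \ref{A} has three steps.
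\begin{enumerate}
\item For $t\in K\sm k$, uncountably many of the classes $\phi[t-a]$, $a\in k$, are ramified along members of a single algebraic family. The Steinberg relations force this family to be a pencil.
\item The class $\phi[x-y]$ defines a correspondence between the bases of the pencils of $x$ and $y$. Such correspondences produce a curve on which the affine group of $k$ acts. This gives an embedding $k\to\kappa$, together with images for $x$ and $y$.
\item We compare each $z\in F$ with the linear forms in $x$ and $y$. The elements $z$ which behave like a function on $Y$ form a valuation ring.
\end{enumerate}
Theorem \ref{B} shows that the first step fails over countable fields. There one can choose the images of a basis one at a time, as norms of larger and larger degree.

\section{Pencils}\label{s:pencils}

Assume that $\dim Y\geq2$. The first fact follows from the finiteness of $H^1_{\text{\'et}}(-,\mu_\ell)$ for smooth $\kappa$-varieties.

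\begin{fact}\label{finite}
The classes supported in a given finite (resp.\ countable) set of divisors form a finite (resp.\ countable) group.
\end{fact}

\begin{lemma}\label{noether}
Let $Z\to T$ be a dominant morphism of $\kappa$-varieties with geometrically integral generic fiber. If $g\in\kappa(Z)^\times$ is an $\ell$-th power in the function fields of a Zariski dense set of closed fibers, then $[g]$ comes from $\kk_1(\kappa(T))$.
\end{lemma}
\begin{proof}
If the cover $w^\ell=g$ had geometrically integral generic fiber over $T$, its general fiber would be integral. So $g$ is an $\ell$-th power in $\kappa(Z)\cdot\overline{\kappa(T)}$. Since $\kappa(Z)|\kappa(T)$ is regular, Kummer theory gives the assertion.
\end{proof}

A {\bf pencil} is a relatively algebraically closed subextension $E$ of $L|\kappa$ of transcendence degree one. We regard $\kk_1(E)$ as a subgroup of $\kk_1(L)$, and recall that $\kk_2(E)=0$. Let $C$ be the smooth projective curve of $E$. A divisor is {\bf horizontal} if its valuation is trivial on $E$. Otherwise it is {\bf vertical}, and lies over a point of $C$. The support of a class in $\kk_1(E)$ consists of vertical divisors.

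\begin{fact}\label{fibers}
Let $E\neq E'$ be pencils.
\begin{enumerate}
\item Over all but finitely many $\gamma\in C$ there is exactly one divisor $D_\gamma$, and its ramification index is one.
\item A class which is trivial on infinitely many $D_\gamma$ lies in $\kk_1(E)$.
\item Only finitely many divisors are vertical for both $E$ and $E'$. In particular, $\kk_1(E)\cap\kk_1(E')$ is finite.
\end{enumerate}
\end{fact}
\begin{proof}
Since $\kappa$ is perfect and $E$ has dimension one, $L|E$ is regular. This gives (1), and (2) follows from Lemma \ref{noether}. For (3), the dominant rational map $Y\dashrightarrow C\times C'$ is flat on a dense open set, and no divisor meeting that set maps to a point.
\end{proof}

\subsection{Bertini}

\begin{lemma}\label{bertini}
Let $\xi,\eta,\zeta\in L^i$, with $\xi,\eta$ algebraically independent over $\kappa$. For $(a,b,c)\in\kappa^3$ put $w=\zeta-a-b\xi-c\eta$. There is a finite set of divisors outside of which a general $w$ has exactly one zero $D_w$, and one has $\ord_{D_w}[w]\neq0$.

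Moreover, given a finite set $\Sigma$ of divisors, a class $\delta\neq0$ and a pencil $E$, for general $w$ one has $D_w\notin\Sigma$, $\delta|_{D_w}\neq0$, and $D_w$ is horizontal for $E$.
\end{lemma}
\begin{proof}
After raising to a power of $p$, we may assume that $\xi,\eta,\zeta$ are regular functions on a smooth dense open set $Y_0\subset Y$. They define a morphism $Y_0\to\mathbb A^3$ whose image has dimension $\geq2$. By Bertini's theorem \cite[Th.~6.3]{Jo}, the zero set $D_w$ of a general $w$ on $Y_0$ is irreducible. The total space of these zero schemes is integral, so the multiplicity of a general one is a power of $p$.

A given divisor equals $D_w$ only for $w$ in a proper closed set. Applying Bertini's theorem to the connected \'etale cover defined by $\delta$, over a smaller open set, gives $\delta|_{D_w}\neq0$. Finally, a non-zero class in $\kk_1(E)$ is trivial on all but finitely many vertical divisors. Taking it for $\delta$ shows that $D_w$ is horizontal.
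\end{proof}

\subsection{Correspondences}

Let $E\neq E'$ be pencils with curves $C,C'$. For $B\subset C\times C'$, we write $B(\gamma)\subset C$ for the fiber over $\gamma\in C'$, and $B(\beta)\subset C'$ for the fiber over $\beta\in C$. A {\bf correspondence} is a reduced closed curve $\Gamma\subset C\times C'$, possibly empty, each component of which dominates both factors. Elements of $E^i$ can be evaluated at points of $C$, since $p$-th roots in $\kappa$ are unique.

\begin{fact}\label{symmetric}
Let $\Gamma$ be a non-empty correspondence and $f\in E^i$. There is a monic polynomial $P_f\in E'^i[T]$ whose value at a general $\gamma$ is $\prod_{\beta\in\Gamma(\gamma)}(T-f(\beta))$. If $f$ is constant on $\Gamma(\gamma)$ for infinitely many $\gamma$, then $P_f$ is a power of $T-f^*$ for some $f^*\in E'^i$.
\end{fact}
\begin{proof}
Take the product, over the components $\Gamma_j$, of the characteristic polynomials of $f$ in the separable extensions $\kappa(\Gamma_j)^i|E'^i$. Having only one root is a closed condition, and $E'^i$ is perfect.
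\end{proof}

\begin{lemma}\label{two}
There is a proper closed subset $B\subset C\times C'$ with the following property. For each $g\in\kk_1(L)$ there are a correspondence $\Gamma$ with no component in $B$, finite sets $Z\subset C$ and $Z'\subset C'$, and non-zero elements $m_j\in\Z/\ell$ attached to the components $\Gamma_j$, such that the following holds. If $\beta\notin Z$, $\gamma\notin Z'$, $(\beta,\gamma)\notin B$, and $u\in\kk_1(E)$ satisfies $g|_{D_\gamma}=u|_{D_\gamma}$, then
\[ \ord_\beta u=\begin{cases}m_j&\text{if }(\beta,\gamma)\in\Gamma_j,\\0&\text{if }(\beta,\gamma)\notin\Gamma.\end{cases} \]
The same holds with $E$ and $E'$ interchanged, for the same $B,\Gamma,Z,Z'$ and other constants $m_j'$.
\end{lemma}
\begin{proof}
We may replace $L$ by a subfield containing $EE'$ over which it is purely inseparable. Indeed, this affects only finitely many divisors, and changes the fields $\kappa(D_\gamma)$ by purely inseparable extensions. So assume that $L|EE'$ is separable. Choose a dense open set $Y_0$ on which $\pi:Y_0\to C\times C'$ is a smooth morphism, and let $B$ be the complement of its image.

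For general $\gamma$ one has $\pi^{-1}(C\times\{\gamma\})=D_\gamma\cap Y_0$. If $T$ is a component of $\pi^{-1}(\beta,\gamma)$, then smoothness gives
\[ \ord_\beta u=\ord_T(u|_{D_\gamma})=\ord_T(g|_{D_\gamma})=\sum_G\ord_G(g)\cdot i_T(G,D_\gamma). \]
Here $G$ runs over the members of $\supp g$ which meet $Y_0$, and $i_T$ is the intersection multiplicity along $T$.

A divisor $G$ which dominates $C\times C'$ contains a fiber component over only finitely many points. Any other $G$ is a component of the preimage of a curve. Let $\Gamma$ be the union of those curves which dominate both factors, and absorb the remaining curves and points into $Z$ and $Z'$. For $(\beta,\gamma)\notin\Gamma$, the sum is then zero.

For a component $\Gamma_j$, choose one $G$ over it. Over all but finitely many points of $\Gamma_j$, this $G$ contains a fiber component $T$ which lies in no other member of $\supp g$. Near the generic point of such a $T$, the divisor $G$ is the scheme-theoretic preimage of $\Gamma_j$. So, with finitely many exceptions, $i_T(G,D_\gamma)$ is the inseparable degree of $\Gamma_j\to C'$. Let $m_j$ be this power of $p$ times $\ord_Gg$, and enlarge $Z'$. The construction of $B$ and $\Gamma$ is symmetric in $E$ and $E'$.
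\end{proof}

\section{Families of Divisors}\label{s:families}

From now until \S\ref{s:unique}, we assume the hypotheses of Theorem \ref{A}, with $\kappa$ algebraically closed. By (N3), $\dim Y\geq2$. We put $h(f)=\phi[f]$ for $f\in F^\times$. The group $\Theta_0=h(k^\times)$ is countable by (N1). The Steinberg relations enter only through the following lemma.

\begin{lemma}\label{rule}
Let $r\neq s$ be in $F^\times$. If $D\in\supp h(r-s)$ and $D\notin\supp h(r)\cup\supp h(s)$, then $h(r)|_D=h(s)|_D$.
\end{lemma}
\begin{proof}
Take the tame symbol along $D$ of the relation $\{h(s/r),h(1-s/r)\}=0$.
\end{proof}

Call $t\in F\sm k$ {\bf active} if the classes $h(t-a)$, $a\in k$, take uncountably many values.

\begin{proposition}\label{pencil}
Let $t$ be active. There is a unique pencil $E_t$ such that $h(t-b)\in\kk_1(E_t)+\Theta_0$ for all $b\in k$. Moreover, suppose that $h(t-a)$ takes uncountably many values as $a$ runs over a subset $A\subset k$. Then for each $b\in k$ there is $a\in A\sm\{b\}$ with $h(t-b)-h(a-b)\in\kk_1(E_t)$.
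\end{proposition}
\begin{proof}
Uniqueness follows from Facts \ref{finite} and \ref{fibers}(3). It remains to find, for a given $A$, a pencil with the last property.

By Fact \ref{finite} and transfinite induction, there are uncountably many pairs $(a_i,D_i)$ with distinct $a_i\in A$ and distinct divisors $D_i\in\supp h(t-a_i)$, none in the support of an element of $\Theta_0$. The Hilbert scheme of $Y$ is a countable union of noetherian schemes. So its locus of integral subschemes contains a smooth irreducible locally closed subvariety $T$ such that $T$ contains uncountably many of the points $[D_i]$, while each proper closed subset of $T$ contains only countably many. Discard the other $i$. The universal family $Z\subset Y\times T$ is integral, is flat over $T$ with integral fibers, and dominates $Y$.

Fix $b\in k$. By Lemma \ref{rule}, the class $h(t-b)-h(a_i-b)$ is trivial on $D_i$ for all but finitely many $i$. Some value $\theta_b\in\Theta_0$ of $h(a_i-b)$ occurs for uncountably many $i$, and the corresponding points are dense in $T$. By Lemma \ref{noether}, the image of $g_b:=h(t-b)-\theta_b$ in $\kk_1(\kappa(Z))$ comes from $\kk_1(\kappa(T))$. The classes $g_b$ take uncountably many values, so infinitely many divisors $G$ occur in their supports.

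The map $Z\to Y$ is generically smooth up to a purely inseparable map. Hence, for all but finitely many $G$, there is a prime divisor $\tilde G$ of $Z$ dominating $G$, with $Z$ regular at its generic point and with ramification index a power of $p$. Suppose that $G\in\supp g_b$. Then $g_b$ has non-zero order along any such $\tilde G$, so $\tilde G$ does not dominate $T$. Therefore $\tilde G$ is the full preimage of a prime divisor $T'$ of $T$. Every member of the family parametrized by $T'$ is contained in $G$, hence equals $G$. Thus $T'$ is the single point $[G]$, and $T$ is a curve.

Now $\kappa(Z)|L$ is finite. For all but finitely many $G$, every extension of $\ord_G$ to $\kappa(Z)$ is given by a divisor $\tilde G$ as above. We have just seen that, for infinitely many $G$, there is only one such divisor and it maps isomorphically onto $G$. All but finitely many $G$ are unramified in the maximal separable subextension of $\kappa(Z)|L$, so this subextension has degree one.

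It follows that $\kappa(T)^{p^n}\subset L$ for some $n$. The algebraic closure of this field in $L$ is a pencil $E$, and all the $g_b$ lie in $\kk_1(E)$.
\end{proof}

\begin{corollary}\label{free}
Let $t\in K\sm k$.
\begin{enumerate}
\item The map $a\mapsto h(t-a)$ is injective outside a countable subset of $k$.
\item The group $\kk_1(E_t)$ contains $\Theta_0$ and all the $h(t-a)$, $a\in k$.
\item There are $x,y\in K$, algebraically independent over $k$, with $E_x\neq E_y$. In particular, $\Theta_0$ is finite.
\end{enumerate}
\end{corollary}
\begin{proof}
The classes $[t-a]$ are linearly independent in $\kk_1(k(t))/\kk_1(k)$, and the map $\kk_1(k(t))\to\kk_1(K)$ has finite kernel. So (1) follows from (N2).

For $c\in k^\times$, apply Proposition \ref{pencil} with $A=c\cdot k^{\times\ell}$ and $b=0$. This gives $h(t)-h(c)\in\kk_1(E_t)$ for all $c$, whence (2).

If all the $E_t$ were equal, then $h(K^\times)\subset\kk_1(E_t)$, contradicting (N3). Two algebraically dependent elements of $K\sm k$ are both independent of a suitable third one. This gives (3).
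\end{proof}

We fix such a pair $x,y$. Note that $E_{bt+d}=E_t$ for $b\in k^\times$ and $d\in k$. We write $C_t$ for the curve of $E_t$.

\section{The Base Field}\label{s:base}

\subsection{Moving Supports}

Let $t\in K\sm k$, and choose $u\in\{x,y\}$ with $E_u\neq E_t$. Suppose that $\gamma\in C_t$ lies outside a suitable finite set, and lies in the support of $h(t-a)$. Then Lemma \ref{rule} gives
\begin{equation}\label{basic}
h(u-t)|_{D_\gamma}=h(u-a)|_{D_\gamma}.
\end{equation}
By Lemma \ref{two}, this confines the support of $h(u-a)$ to a finite set which depends only on $\gamma$. By Corollary \ref{free}(1), this is possible for only finitely many $a$ outside a fixed countable set.

Hence only finitely many points of $C_t$ lie in the support of $h(t-a)$ for uncountably many $a$. Let $S_t(a)\subset C_t$ be the support of $h(t-a)$ with these points removed. There is then a countable set $k_0\subset k$ such that
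\begin{equation}\label{moving}
\text{each point of $C_t$ lies in $S_t(a)$ for only finitely many $a\notin k_0$.}
\end{equation}
For almost all $a$, the set $S_t(a)$ is non-empty and avoids any given finite set.

\begin{lemma}\label{blocks}
There are $n\geq1$ and $m\in(\Z/\ell)^\times$ such that, for almost all $a$, the set $S_x(a)$ has $n$ points and $h(x-a)$ has order $m$ at each of them.

Moreover, for all but finitely many $c\in k$ there is a correspondence $\Gamma\subset C_x\times C_y$ such that, for almost all $a$,
\[ \Gamma(\gamma)=S_x(a)\ \text{ for }\gamma\in S_{y+c}(a),\qquad\Gamma(\beta)=S_{y+c}(a)\ \text{ for }\beta\in S_x(a). \]
\end{lemma}
\begin{proof}
Let $B$ be as in Lemma \ref{two}, and let $\Gamma_c$ be the correspondence attached to $h(x-y-c)$. Let $n_c$ be the number of points of $\Gamma_c(\gamma)$ for general $\gamma$. Apply \eqref{basic} to $x$ and $y+c$, in both orders. (The sign $h(-1)$ lies in $\kk_1(E_x)\cap\kk_1(E_y)$, so it is harmless.) By Lemma \ref{two}, for almost all $a$, all $\beta\in S_x(a)$ and all $\gamma\in S_{y+c}(a)=S_y(a-c)$, one has
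\begin{equation}\label{hidden}
\Gamma_c(\gamma)=S_x(a)\sm B(\gamma),\qquad\Gamma_c(\beta)=S_{y+c}(a)\sm B(\beta),\qquad\#\Gamma_c(\gamma)=n_c.
\end{equation}
We must remove the contribution of $B$.

Let $c_1,c_2,\ldots$ be distinct elements of $k$. For almost all $a$, the equalities \eqref{hidden} hold for every $c_i$, the sets $S_y(a-c_i)$ are non-empty, and $B(\beta)$ is finite for $\beta\in S_x(a)$. By \eqref{moving}, for almost all $a$ the union of these finitely many $B(\beta)$ meets $S_y(a-c_i)$ for only finitely many $i$. Hence $n_{c_i}=\#S_x(a)$ for all large $i$.

The sequence was arbitrary. So $n_c$ has a constant value $n$ outside a finite set of $c$, and $\#S_x(a)=n$ for almost all $a$. If $n_c=n$, then \eqref{hidden} shows that $S_x(a)\times S_{y+c}(a)$ is disjoint from $B$ for almost all $a$. So we may take $\Gamma=\Gamma_c$.

Finally, let $\beta\in S_x(a)$. For almost all $a$, each component $\Gamma_j$ of $\Gamma$ contains a point $(\beta,\gamma)$, and then $\gamma\in S_{y+c}(a)$. By Lemma \ref{two}, $\ord_\beta h(x-a)=m_j$. So the $m_j$ have a common value $m$.
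\end{proof}

\subsection{Germs}

A {\bf germ} is a function $k\to\kappa$, defined and considered outside a countable set. The group $\Aff(k)$ of maps $a\mapsto ba+d$ acts on the $\kappa$-algebra of germs by substitution.

Let $\Ec_t\subset E_t^i$ be the perfect subfield of functions which are constant on $S_t(a)$ for almost all $a$. Taking this constant value embeds $\Ec_t$ in the algebra of germs. We denote the image by $\hat\Ec_t$.

\begin{lemma}\label{germs}
One has $\hat\Ec_x=\hat\Ec_y$, and this field $\Ec$ is stable under $\Aff(k)$, which acts faithfully on it. Moreover, $[E_x^i:\Ec_x]\leq n$.
\end{lemma}
\begin{proof}
Let $c$ and $\Gamma$ be as in Lemma \ref{blocks}, and let $f\in E_x^i$. The coefficients of the polynomial $P_f$ of Fact \ref{symmetric} lie in $\Ec_{y+c}$. Their germs are the coefficients of $\prod_{\beta\in S_x(a)}(T-f(\beta))$. If $f\in\Ec_x$, then $f^*\in\Ec_{y+c}$ has the same germ as $f$. By symmetry, $\hat\Ec_x=\hat\Ec_{y+c}$.

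We may thus move $P_f$ to a monic polynomial of degree $n$ over $\Ec_x$. Its value at $f$ vanishes on $S_x(a)$ for almost all $a$, hence is zero. This proves the degree bound.

The same argument applies with $bx+d$ in place of $x$, and we can choose one $c$ which works for both. So $\hat\Ec_{bx+d}=\hat\Ec_x$, which is the stability under $\Aff(k)$. Translating by $c$ now gives $\hat\Ec_y=\hat\Ec_x$.

By \eqref{moving}, a non-constant germ in $\Ec$ is finite-to-one outside a countable set. So it cannot be invariant under an infinite set of translations. Every non-trivial normal subgroup of $\Aff(k)$ contains all translations, so the action is faithful.
\end{proof}

\begin{proposition}\label{sigma}
There are a field embedding $\sigma:k\to\kappa$ and a germ $s$ with $\Ec=\kappa(s)^i$ such that, for each $b\in k^\times$ and $d\in k$,
\[ s(ba+d)=\sigma(b)s(a)+\sigma(d)\quad\text{for almost all }a. \]
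\end{proposition}
\begin{proof}
By Lemma \ref{germs}, $\Ec$ is the perfect closure of a one-variable function field $\Ec_0|\kappa$. The function fields over $\kappa$ with perfect closure $\Ec$ are the fields $\Ec_0^{p^j}$, $j\in\Z$. So $\Aff(k)$ acts on this chain through a homomorphism to $\Z$, which we take to be trivial if $p=1$. Its kernel $H$ contains the translations, which are commutators, and an infinite group $H_0$ of scalings.

The group $H$ acts faithfully on the curve of $\Ec_0$, and has no abelian subgroup of finite index. So this curve has genus zero. The translations form an infinite abelian subgroup of ${\rm PGL}_2(\kappa)$. They cannot lie in a torus, because $H$ would normalize that torus. So they lie in a unipotent subgroup. Hence $\Ec_0=\kappa(s)$ with $s(a+d)=s(a)+\sigma(d)$, where $\sigma$ is additive and injective. We scale $s$ so that $\sigma(1)=1$.

For $b\in k^\times$, one has $s(ba)=M(s(a)^{q(b)})$ for a M\"obius transformation $M$ and an integral power $q(b)$ of $p$. Translating $a$ by $d$ gives $M(X+\sigma(d)^{q(b)})=M(X)+\sigma(bd)$. So $M$ is affine with slope $\sigma(b)$, and
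\[ \sigma(bd)=\sigma(b)\sigma(d)^{q(b)}. \]
For $d\in H_0$, interchanging $b$ and $d$ gives $\sigma(bd)=\sigma(b)\sigma(d)$. Since $H_0$ is infinite, $q(b)=1$. Thus $\sigma$ is a field embedding, and the scalings act on $s$ by commuting affine maps with slopes $\sigma(b)$. These maps have a common fixed point in $\kappa$. Subtract it from $s$.
\end{proof}

Let $x'\in\Ec_x$ and $y'\in\Ec_y$ be the functions with germ $s$. They are algebraically independent over $\kappa$, because $E_x\neq E_y$.

By Lemma \ref{germs}, the fibers of $x'$ on $C_x$ have at most $n$ points. So, for almost all $a$, the set $S_x(a)$ is the whole fiber $x'=s(a)$. A general fiber has the same multiplicity, a power of $p$, at each of its points. The same reasoning applies to $y$. By Lemma \ref{blocks} and Fact \ref{finite}, there are $\eps_x,\eps_y\in(\Z/\ell)^\times$ and a finite group $\Theta\supset\Theta_0$ such that, for almost all $a$,
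\begin{equation}\label{approx}
h(x-a)-\eps_x[x'-s(a)]\in\Theta,\qquad h(y-a)-\eps_y[y'-s(a)]\in\Theta.
\end{equation}

\section{The Main Proof}\label{s:main}

Put $U=k+kx+ky$. For $f=d+bx+cy\in U$, put $f'=\sigma(d)+\sigma(b)x'+\sigma(c)y'$. Zariski dense subsets of $U\cong k^3$ remain dense in $\kappa^3$ after applying $\sigma$. Thus Lemma \ref{bertini} applies to the functions $\zeta-g'$, for fixed $\zeta\in L^i$ and $g$ general in any dense subset of $U$.

\subsection{Linear Forms}

\begin{lemma}\label{linear}
There is $\eps\in(\Z/\ell)^\times$ such that $h(f)=\eps[f']$ for all non-zero $f\in U$. In particular, $\Theta_0=0$.
\end{lemma}
\begin{proof}
First let $f=d+bx+cy$ with $bc\neq0$. For $a\in k$ put $a^*=-(ba+d)/c$, so that $f-c(y-a^*)=b(x-a)$. For almost all $a$, choose $\beta\in S_x(a)$. Lemma \ref{rule} gives
\[ h(f)|_{D_\beta}=h(c(y-a^*))|_{D_\beta}. \]
On $D_\beta$ one has $x'=s(a)$, so $y'-s(a^*)=f'/\sigma(c)$ there, by Proposition \ref{sigma}. By \eqref{approx}, there is $\theta\in\Theta$ such that $h(f)-\eps_y[f']-\theta$ is trivial on infinitely many $D_\beta$. Using Fact \ref{fibers}(2), and then symmetry, we get
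\[ h(f)-\eps_y[f']\in\kk_1(E_x)+\Theta,\qquad h(f)-\eps_x[f']\in\kk_1(E_y)+\Theta. \]
For general $f$, take orders along $D_{f'}$, which is horizontal for both pencils. This gives $\eps_x=\eps_y=:\eps$.

Put $\delta(f)=h(f)-\eps[f']$. When $bc\neq0$, this class lies in the group $(\kk_1(E_x)+\Theta)\cap(\kk_1(E_y)+\Theta)$, which is finite. So $\delta$ has a constant value $\delta_0$ on a dense subset $\Lambda\subset U$.

Now let $f\in U$ be any non-zero element, and let $g\in f-\Lambda$ be general. Then $D=D_{g'}$ lies in $\supp h(g)$, but not in the support of $h(f)$ or $h(f-g)$. By Lemma \ref{rule}, $\delta(f)-\delta_0$ is trivial on $D$. By Lemma \ref{bertini}, $\delta(f)=\delta_0$. Finally, $\delta_0=\delta(1)=0$.
\end{proof}

\subsection{Matched Pairs}

We say that $(z,\zeta)\in F\times L^i$ is {\bf matched} if, for every $f\in U$ with $f'\neq\zeta$, one has $z\neq f$ and
\[ h(z-f)=\eps[\zeta-f']. \]
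The pairs $(f,f')$ with $f\in U$ are matched. If $(z,\zeta)$ is matched, then so are $(z+f,\zeta+f')$ and $(az,\sigma(a)\zeta)$, for $f\in U$ and $a\in k$.

The function $\zeta$ is determined by $z$. Indeed, if $(z,\zeta_1)$ is also matched, then $\zeta-\zeta_1$ vanishes on $D_{\zeta-g'}$ for general $g$, hence on infinitely many divisors.

\begin{lemma}\label{criterion}
Let $z\in F$, $\zeta\in L^i$, and let $E$ be a pencil. If $h(z-g)-\eps[\zeta-g']\in\kk_1(E)$ for general $g\in U$, then $(z,\zeta)$ is matched.
\end{lemma}
\begin{proof}
Let $f\in U$ with $f'\neq\zeta$. For general $g$, the divisor $D=D_{\zeta-g'}$ is horizontal for $E$, so it lies in $\supp h(z-g)$. Along $D$, the function $g'-f'$ is a unit with the same residue as $\zeta-f'$. So $D\notin\supp h(g-f)$, and in particular $z\neq f$. Lemma \ref{rule} gives
\[ h(z-f)|_D=h(g-f)|_D=\eps[\zeta-f']|_D. \]
We conclude by Lemma \ref{bertini}.
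\end{proof}

\begin{lemma}\label{active}
Every active $z\in F$ belongs to a matched pair.
\end{lemma}
\begin{proof}
By symmetry, we may assume that $E_z\neq E_x$. Let $B\subset C_x\times C_z$ be as in Lemma \ref{two}. All the classes $h(z-a)$ lie in $\kk_1(E_z)$. Choose uncountably many pairs $(a_i,\gamma_i)$, with distinct $a_i\in k$ and distinct $\gamma_i\in C_z$, such that $\ord_{\gamma_i}h(z-a_i)\neq0$ and $B(\gamma_i)$ is finite.

For each $i$, the fiber $x'=\sigma(a_i-c)$ on $C_x$ is disjoint from $B(\gamma_i)$ for all but finitely many $c\in k$. Letting $c$ run over a countably infinite set, we find one $c$ which works for infinitely many $i$. We keep only these $i$, and discard finitely many more as needed. By Lemmas \ref{rule} and \ref{linear},
\[ h(x+c-z)|_{D_{\gamma_i}}=\eps[x'-\sigma(a_i-c)]|_{D_{\gamma_i}}. \]
By Lemma \ref{two}, the correspondence $\Gamma$ of $h(x+c-z)$ has $\Gamma(\gamma_i)$ equal to the fiber $x'=\sigma(a_i-c)$. Fact \ref{symmetric}, applied to $x'+\sigma(c)$, gives $\zeta\in E_z^i$ with $\zeta(\gamma_i)=\sigma(a_i)$.

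Now let $g\in U$ with $g\neq z$ and $g'\neq\zeta$. For all but finitely many $i$, Lemma \ref{rule} gives
\[ h(z-g)|_{D_{\gamma_i}}=h(a_i-g)|_{D_{\gamma_i}}=\eps[\zeta-g']|_{D_{\gamma_i}}. \]
By Fact \ref{fibers}(2), Lemma \ref{criterion} applies with $E=E_z$.
\end{proof}

\subsection{The Valuation}

Let $\Oc$ be the set of $z\in F$ which belong to a matched pair $(z,\zeta)$, and put $\iota(z)=\zeta$. Taking $f=0$ in the definition gives
\begin{equation}\label{units}
h(z)=\eps[\iota(z)]\quad\text{for $z\in\Oc$ with $\iota(z)\neq0$.}
\end{equation}

\begin{lemma}\label{ring}
The set $\Oc$ is a local ring containing $K$, and $\iota$ is a ring homomorphism whose kernel is the maximal ideal.
\end{lemma}
\begin{proof}
Let $(z_1,\zeta_1)$ and $(z_2,\zeta_2)$ be matched, with $z_2\neq0$. Assume first that $\zeta_1\notin\kappa$, and let $E$ be the pencil with $\zeta_1\in E^i$. Fix a general $g\in U$. For all but finitely many $a\in k$, choose a zero $\gamma$ of $\zeta_1-\sigma(a)$ on the curve of $E$. Then $D=D_\gamma$ lies in $\supp h(z_1-a)$, and Lemma \ref{rule} gives
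\begin{align*}
h(z_1+z_2-g)|_D&=h(a+z_2-g)|_D=\eps[\zeta_1+\zeta_2-g']|_D,\\
h(z_1z_2-g)|_D&=h(az_2-g)|_D=\eps[\zeta_1\zeta_2-g']|_D.
\end{align*}
By Fact \ref{fibers}(2) and Lemma \ref{criterion}, the sum and the product of the two pairs are matched. If $\zeta_1\in\kappa$, write $z_1=(z_1+x)-x$ to reduce to the previous case. So $\Oc$ is a ring and $\iota$ is a homomorphism.

Let $(z,\zeta)$ be matched with $\zeta\neq0$. For $f\in U$ with $f'\neq1/\zeta$, \eqref{units} gives
\[ h(1/z-f)=h(1-fz)-h(z)=\eps[1/\zeta-f']. \]
So $z$ is a unit of $\Oc$, and $\Oc$ is local with maximal ideal $\ker\iota$. Finally, every element of $K\sm k$ is active, so $K\subset\Oc$ by Lemma \ref{active}.
\end{proof}

\begin{lemma}\label{valuation}
The ring $\Oc$ is a valuation ring of $F$.
\end{lemma}
\begin{proof}
Let $z\notin\Oc$. For $f\in U$, the element $z-f$ is not in $\Oc$, so it is not active. Hence some class $u_f$ equals $h(z-f-a)$ for infinitely many $a\in k$. Let $g\in U$ with $f-g\notin k$. Apply Lemma \ref{rule} to $z-g$ and $z-f-a$, along the zeros of $(f-g+a)'$. By Fact \ref{fibers}(2), we get
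\[ u_f-h(z-g)\in\kk_1(E_{f-g}). \]

Take $f=bx+cy$ with $c\neq0$, and use this for $g=0$ and $g=x$. Let $D\in\supp u_f$, and suppose that $D$ is neither a pole of $x'$ or $y'$, nor in the support of $h(z)$ or $h(z-x)$. Then $f'$ and $f'-x'$ are constant on $D$. Hence so are $x'$ and $y'$, and Fact \ref{fibers}(3) leaves finitely many possibilities for $D$.

Thus these $u_f$ lie in a finite group, and one value $u$ occurs for a dense set of $(b,c)$. It follows that $h(z-g)=u$ for all $g$ in a dense subset of $U$.

Let $w\in K$. For general $g$ in this dense set, apply Lemma \ref{rule} to $z-w$ and $z-g$ along $D_{\iota(w)-g'}$. By Lemma \ref{bertini}, we get $h(z-w)=u$. So for non-zero $f\in U$,
\[ h(1/z-f)=h(f)+h(z-1/f)-h(z)=\eps[f']. \]
Hence $(1/z,0)$ is matched, and $1/z\in\Oc$.
\end{proof}

Together with \eqref{units}, this proves existence in Theorem \ref{A} when $\kappa$ is algebraically closed.

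\subsection{Uniqueness}\label{s:unique}

Let $(v_1,\iota_1,\eps_1)$ be another triple as in Theorem \ref{A}, and let $t\in K\sm k$. For all $a\in k$ one has
\[ \eps[\iota t-\iota a]=h(t-a)=\eps_1[\iota_1t-\iota_1a]. \]
So $\iota t$ and $\iota_1t$ are non-constant, and both lie in $E_t^i$ by Fact \ref{fibers}(3). On $C_t$, their fibers over $\iota a$ and $\iota_1a$ coincide for all but finitely many $a$. Hence the image of $C_t$ under $(\iota t,\iota_1t)$ is purely inseparable over both factors. This means that $\iota_1t=M((\iota t)^q)$, for a M\"obius transformation $M$ and an integral power $q$ of $p$.

It follows that $\iota_1a=M((\iota a)^q)$ for all but finitely many $a$. By density, $M$ is both additive and multiplicative, so it is the identity. Since $k$ is infinite, $q$ does not depend on $t$. After a Frobenius twist, we may thus assume that $\iota_1=\iota$ on $K$, and then $\eps_1=\eps$.

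For $z$ in the valuation ring of $v_1$, the pair $(z,\iota_1\bar z)$ is matched. So $\Oc$ dominates this valuation ring, and the two places coincide.

\subsection{Descent}\label{s:descent}

Now let $\kappa$ be arbitrary. Apply the above to $\bar\phi$, obtaining $v$, $\eps$ and $\iota:Fv\to(L\bar\kappa)^i$. Let $\tau$ be an automorphism of $(L\bar\kappa)^i$ over $L^i$. Then $\tau\iota$ also induces $\eps^{-1}\bar\phi$, so $\tau\iota=\Frob^n\iota$ for some $n$. The transcendental element $x'$ has a finite orbit under $\tau$, so $\tau\iota=\iota$. Thus $\iota(Fv)\subset L^i$ and $\iota(k)\subset\kappa^i$.

For a $v$-unit $u$, put $\delta(u)=\phi[u]-\eps[\iota\bar u]$. This class dies in $\kk_1(L\bar\kappa)$, so it lies in $\kk_1(\kappa)$ by Hilbert's Theorem 90. We must show that it is zero.

After a purely inseparable extension, we may assume that $\kappa$ is perfect and that $x',y',\iota\bar u\in L$. Take $Y$ to be a normal projective model over $\kappa$. For general $g\in U$, the divisor $D_{\iota\bar u-g'}$ on $Y_{\bar\kappa}$ is Galois invariant, by its uniqueness in Lemma \ref{bertini}. So it comes from a geometrically integral divisor $D$ on $Y$, and $\kk_1(\kappa)\to\kk_1(\kappa(D))$ is injective.

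Lemma \ref{rule} is valid over any base field. Applied to $u$ and $g$ along $D$, it gives $\delta(u)=\delta(g)$ for general $g$. The same holds with $1$ in place of $u$, so $\delta(u)=\delta(1)=0$. Uniqueness follows from uniqueness over $\bar\kappa$. This completes the proof of Theorem \ref{A}.

\section{Countable Base Fields}\label{s:countable}

We now prove Theorem \ref{B}. Let $k$ be countable and algebraically closed, let $K=k(x,y)$, and put $V=\kk_1(K)$. Degrees of divisors are taken with respect to a fixed very ample class on $Y$.

\begin{lemma}\label{norms}
Let $W\subset\kk_1(L)$ be a finite subgroup, $w\in\kk_1(L)\sm W$, $\Sigma$ a finite set of divisors, and $N\geq1$. Then there are a class $\zeta$ with $\{\zeta,W\}=0$ and a divisor $D\notin\Sigma$ of degree $\geq N$, such that $\ord_D\zeta=1$ and $w|_D\neq0$.
\end{lemma}
\begin{proof}
Let $\tilde Y$ be the normalization of $Y$ in the Kummer extension $M=L(W^{1/\ell})$. Choose $f\in M^\times$ whose divisor of zeros $\tilde D$ is a general member of a sufficiently high very ample system on $\tilde Y$, and whose poles form a fixed member. Put $\zeta=[{\rm N}_{M|L}f]$. The projection formula gives $\{\zeta,W\}=0$.

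By Bertini's theorem, $\tilde D$ is integral. It has trivial stabilizer in $\Gal(M|L)$, since for each $\tau\neq1$ a general member contains a point $P$ without containing $\tau P$. So the image $D$ of $\tilde D$ is birational to $\tilde D$, has large degree, and satisfies $\ord_D\zeta=1$. The class $w$ remains non-zero in $\kk_1(M)$. As in Lemma \ref{bertini}, it is non-trivial on $\tilde D$.
\end{proof}

\begin{lemma}\label{functionals}
There are non-zero linear forms $\lambda_n,\mu_n:V\to\Z/\ell$, $n\geq1$, such that:
\begin{enumerate}
\item the forms $\omega_n(f,g)=\lambda_n(f)\mu_n(g)-\lambda_n(g)\mu_n(f)$ factor through $\kk_2(K)$, and have no common kernel there;
\item for each $f\in V$, one has $\lambda_n(f)=0$ for all but finitely many $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\kk_2(k(x))=0$, Milnor's exact sequence \cite{Mi} shows that the tame symbols embed $\kk_2(K)$ in $\bigoplus_i\kk_1(k(P_i))$. Here $P_1,P_2,\ldots$ are the closed points of the affine line over $k(x)$.

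Choose a uniformizer at $P_i$, which gives a surjection $V\to\kk_1(k(P_i))$. Compose it with the coordinate forms of a basis of $\kk_1(k(P_i))$, to get forms $\chi_{ij}$ on $V$. The pairs $(\ord_{P_i},\chi_{ij})$ satisfy (1), in either order.

Enumerate $V=\{f_1,f_2,\ldots\}$. If $\chi_{ij}$ kills $f_1,\ldots,f_i$, put $(\lambda,\mu)=(\chi_{ij},\ord_{P_i})$. For each $i$, this covers all but finitely many $j$. For the remaining $j$, use the opposite order. A given $f$ has non-zero order at only finitely many $P_i$, and for each $i$ it is killed by all but finitely many $\chi_{ij}$. This gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We construct a linear map $\psi:V\to\kk_1(L)$, classes $\zeta_n\in\kk_1(L)$, and linearly independent $\alpha_n\in\kk_2(L)$, such that
\begin{equation}\label{relations}
\{\psi f,\psi g\}=0,\qquad\{\zeta_m,\zeta_n\}=0,\qquad\{\zeta_n,\psi f\}=\mu_n(f)\,\alpha_n.
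\end{equation}
The $\zeta_n$ and the values of $\psi$ on a basis are chosen one at a time by Lemma \ref{norms}. At the $N$-th choice, we require the new class to be ramified along a divisor of degree $\geq N$ which is not in the support of any earlier class. In particular, the chosen classes are linearly independent.

Start with $V_0=0$. Suppose that $\zeta_1,\ldots,\zeta_n$ have been chosen, and that $\psi$ is defined on a finite subspace $V_n$ with
\[ V=V_n+\bigcap_{i\leq n}\ker\mu_i. \]
Choose a finite subspace $V_{n+1}\supset V_n$ which contains $f_{n+1}$ and has the same property for $n+1$. There is a complement to $V_n$ in $V_{n+1}$ on which $\mu_1,\ldots,\mu_n$ vanish. Define $\psi$ on a basis of this complement, each time taking $W$ to be the span of all earlier classes. The relations \eqref{relations} are preserved.

Next choose $f\in V_{n+1}$ with $\mu_{n+1}(f)=1$. Choose $\zeta_{n+1}$ by Lemma \ref{norms}, with
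\[ W=\langle\zeta_1,\ldots,\zeta_n\rangle+\psi(V_{n+1}\cap\ker\mu_{n+1}),\qquad w=\psi f. \]
Put $\alpha_{n+1}=\{\zeta_{n+1},w\}$. Its tame symbol along the new divisor is non-zero, whereas those of $\alpha_1,\ldots,\alpha_n$ vanish. This completes the induction.

Now put $\phi(f)=\psi(f)+\sum_n\lambda_n(f)\zeta_n$, which is a finite sum by Lemma \ref{functionals}(2). The map $\phi$ is injective, and \eqref{relations} gives
\[ \{\phi f,\phi g\}=\sum_n\omega_n(f,g)\,\alpha_n. \]
By Lemma \ref{functionals}(1), $\phi$ is a Milnor morphism which is injective on $\kk_2(K)$. Since $\kk_n(K)=0$ for $n\geq3$, it is injective on the whole ring.

A non-zero combination of the chosen classes, whose last term is the $N$-th choice, is ramified along a divisor of degree $\geq N$. So the supports of any infinite set of classes in $\phi(V)$ contain divisors of unbounded degree.

Suppose that $\phi=\eps\cdot\iota_*$. Then $\iota(k)\subset\kappa$, because $k^\times$ is $\ell$-divisible. The classes $\phi[x-a]=\eps[\iota x-\iota a]$, $a\in k$, are then infinite in number and have supports of bounded degree. This is a contradiction.
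\end{proof}

\section{Concluding the Proofs}\label{s:final}

We use the following case of \cite[Lemma 6.2]{To18}. If $\xi,\eta\in L$ are algebraically independent over an algebraically closed field $\kappa$, then
\begin{equation}\label{nonzero}
\{\xi-a,\eta-b\}\neq0\ \text{ in $\kk_2(L)$, for general }(a,b)\in\kappa^2.
\end{equation}
In particular, $\kk_2(K)\neq0$ in the Main Theorem. So an injective homomorphism as in that theorem is non-degenerate, and the Main Theorem follows from Theorems \ref{A} and \ref{B}.

\subsection{Proof of Theorem \ref{C}}

In each case, openness implies that the induced Milnor morphism $\phi$ has finite kernel. Theorem \ref{A} gives $\phi=\eps\cdot\iota_*$, which proves (1).

\smallskip\noindent\emph{Proof of (2).}
The Kummer dual of the homomorphism is a map $\hat\phi:K^\times\to\varprojlim_nL^\times/\ell^n$. It respects the Steinberg relation modulo every $\ell^n$. Indeed, the vanishing of a cup product means that a pair of characters lifts to the Heisenberg group over $\Z/\ell^n$, and such a lift factors through $\Pi^c$.

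After a finite purely inseparable extension of $L$, we may assume that $\iota(K)\subset L$. Suppose that $\hat\phi-\eps_n\iota_*$ is divisible by $\ell^n$, with $n\geq1$ and $\eps_n\in\Z_\ell^\times$. Let $\psi:K^\times\to\kk_1(L)$ be the reduction of the quotient. It kills $k^\times$. It suffices to show that $\psi$ is a multiple of $\iota_*$, since we can then improve $\eps_n$ and pass to the limit.

Let $r\neq s$ be in $K^\times$. Let $D$ be a divisor along which $\iota r$ and $\iota s$ are units, $\psi(r)$ and $\psi(s)$ are unramified, and $\iota(r-s)$ has order prime to $\ell$. The tame symbol modulo $\ell^{n+1}$ of the Steinberg relation for $s/r$ gives
\begin{equation}\label{linearized}
\psi(r)|_D=\psi(s)|_D.
\end{equation}
Taking $r=t\in K\sm k$ and $s\in k$, we get $\psi(t)\in\kk_1(E_t)$, by Fact \ref{fibers}(2).

Let $f\in U$ be general, and apply this to $t=f$, $f/x$ and $f/y$. Outside a fixed finite set of divisors, the functions $f'$, $f'/x'$ and $f'/y'$ are constant on every $D\in\supp\psi(f)$. So either $f'$ vanishes on $D$, or $x'$ and $y'$ are constant on $D$. By Fact \ref{fibers}(3) and Lemma \ref{bertini}, it follows that $\psi(f)=m(f)[f']+\theta(f)$, with $m(f)\in\Z/\ell$ and $\theta(f)$ in a fixed finite group.

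Both $m$ and $\theta$ are constant on a dense subset $\Lambda\subset U$. After changing $\eps_n$ by a multiple of $\ell^n$, we may assume that $m=0$ on $\Lambda$. For any $r\in K^\times$, apply \eqref{linearized} to $r$ and a general $g\in\Lambda$, along $D_{\iota r-g'}$. Lemma \ref{bertini} gives $\psi(r)=\theta$. Taking $r=1$ shows that $\psi=0$.

\smallskip\noindent\emph{Proof of (3).}
Let $\Phi:\Gal_L\to\Gal_K$ be the homomorphism. For a finite Galois extension $K'|K$, let $L'$ be the fixed field of $\Phi^{-1}(\Gal_{K'})$. The induced Milnor morphism $\phi':\kk_1(K')\to\kk_1(L')$ has finite kernel. It agrees with $\eps\cdot\iota_*$ on $\kk_1(K)$, so it is non-zero on $\kk_2$ by \eqref{nonzero}.

Apply Theorem \ref{A} to $\phi'$, and its uniqueness statement to $\phi'|_{\kk_1(K)}$. We find exactly one embedding $\iota':K'\to L'^i$ which extends $\iota$ and satisfies $\phi'=\eps\cdot\iota'_*$. By uniqueness, these embeddings are compatible as $K'$ grows, and $\tau\circ\iota'\circ\Phi(\tau)^{-1}=\iota'$ for all $\tau\in\Gal_L$. Their union is the required embedding. \qed

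\subsection{Proof of Theorem \ref{D}}\label{s:proofD}

Let $\phi$ be the degree one part of the isomorphism. Condition (N1) is clear. Condition (N2) holds because the kernel of $\kk_1(L)\to\kk_1(L\bar\kappa)$ is the countable group $\kk_1(\kappa)$. Condition (N3) follows from \eqref{nonzero}, with $a,b\in\kappa$.

Applying Theorem \ref{A} to $\phi$ and $\phi^{-1}$, we get embeddings $K^i\to L^i$ and $L^i\to K^i$. Their two compositions induce scalars on $\kk_1$. By uniqueness, both compositions are powers of Frobenius. So the embeddings are isomorphisms.

Finally, take $\ell=2$, and recall that local fields of characteristic zero are uncountable and have finitely many square classes. By Harrison's criterion \cite{Ha}, an isomorphism of Witt rings yields an isomorphism of square class groups which preserves $-1$ and the sets of values of binary forms. One has $\{f,g\}=0$ if and only if $\langle1,-f\rangle$ represents $g$. So this isomorphism and its inverse are Milnor morphisms, and the first assertion applies. \qed

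\end{document}
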